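# Optimal Global Convergence for Monotone Equations at Quasi-Newton Cost

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how fast a monotone equation in $\mathbb R^d$ can be solved from operator values alone. The optimal rates are attained deterministically, with $O(d^2)$ arithmetic operations per iteration. For a monotone $L_1$-Lipschitz operator and initial distance $R$, the residual and the duality gap reach relative accuracy $\epsilon$ in $O(d\log(1+\frac1{d\epsilon}))$ iterations. No smoothness of the Jacobian is needed, and we prove a matching lower bound for deterministic methods in every dimension. For a strongly monotone operator with condition number $\kappa$, the optimal complexity is $\Theta(m\log\frac{\kappa}{m\epsilon})$, where $m=\min\{\kappa,d\}$. If the Jacobian is also Lipschitz, we obtain a global error bound of order $4^{-\tau^{k-k_0}}$, where $\tau^{d+1}=\tau^d+1$, and we show that no deterministic method has a larger order than $\tau$. These results improve the rates $\sqrt d/k^{1.25}$ and $k^{-\Theta(k)}$ of Jiang and Mokhtari. The main tool is a new cutting-plane method that uses only rank-one updates of a non-symmetric matrix.

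## 1 Introduction

We consider the equation
$$F(z)=0,\tag{1}$$
where $F:\mathbb R^d\to\mathbb R^d$ is monotone and only its values can be queried. Convex minimization and convex-concave minimax optimization are special cases. A quasi-Newton method spends $O(1)$ evaluations and about $d^2$ arithmetic operations per iteration. We ask for the best global rate possible at this cost.

**Global rates for quasi-Newton methods.** Jiang and Mokhtari [JM24] learn the Jacobian online within a proximal extragradient scheme. They assume that $F$ is $L_1$-Lipschitz and that $\nabla F$ is $L_2$-Lipschitz. For monotone $F$, they bound the gap by $O(\min\{1/k,\sqrt d/k^{1.25}\})$. For $\mu$-strongly monotone $F$, with $\kappa=L_1/\mu$ and $R=\|z_0-z^*\|$, they prove
$$\|z_k-z^*\|^2\le\Big(1+\frac c\kappa\max\big\{1,\sqrt{k/M}\big\}\Big)^{-k}R^2,\qquad M=O\Big(d+\frac{L_2^2R^2}{\mu L_1}\Big).$$
For minimization, Mokhtari and Patitucci [MP26] obtain the rate $O(\min\{k^{-2},dk^{-3}\})$ and a superlinear bound of the form $(1+k^2/B^2)^{-k}$ with $B=\tilde O(d\kappa)$. For minimax problems, lazy Jacobian updates cost the equivalent of $O(d+d^{2/3}\epsilon^{-2/3})$ evaluations [CLZ25].

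**Cutting-plane methods.** At high accuracy, localization needs fewer evaluations than these polynomial rates. It solves monotone and fixed-point problems with $O(d\log(1/\epsilon))$ evaluations and expensive steps [HKS99, NOR10]. Building on [Vai96, LSW15], the method of [JLSW20] uses $O(d\log(d/\epsilon))$ cuts and $O(d^2)$ amortized operations per cut. It relies on randomization and fast rectangular matrix multiplication.

**Local order of convergence.** Let $\tau=\tau_d>1$ be the root of $\tau^{d+1}=\tau^d+1$, so that $\log\tau_d\sim(\log d)/d$. Wolfe's secant method [Wol59] has local order $\tau$ when its steps are uniformly independent [OR70]. Related efficiency and maximal-order results for particular families of iterations appear in [Bre73, Jan79]. In [GSW06], the independence assumption is removed by using derivative information.

**Lower bounds.** The known bounds for Lipschitz operators require a dimension at least comparable to the number of queries [Nem92, JR26]. Jang and Ryu [JR26] point to a dimension-dependent theory for fixed points as an open direction. The classical bound $\Omega(d\log(1/\epsilon))$ of [NY83] concerns nonsmooth functions.

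**Contributions.** All our methods are deterministic. Each iteration uses at most two evaluations and $O(d^2)$ operations.

1. *Monotone operators.* Without any assumption on the Jacobian, we prove
$$\|F(z_k)\|\le\frac{5L_1R}{d\,(e^{k/(Cd)}-1)}$$
and a corresponding bound on the gap (Theorem 5.2). This is $O(1/k)$ for $k\le d$ and exponentially small afterwards. Up to absolute constants in the prefactor and the exponent, it is optimal for every $k$ and $d$ (Theorem 6.2).
2. *Strongly monotone operators.* With $m=\min\{\kappa,d\}$, the complexity is $\Theta(m\log\frac\kappa{m\epsilon})$ (Theorems 5.1 and 6.2).
3. *Superlinear convergence.* If the Jacobian is Lipschitz, the error decays as $4^{-\tau^{k-k_0}}$ from any starting point, with $k_0=O(d+m\log(2+L_2R/\mu))$. The order $\tau$ is optimal among all deterministic methods, whatever their memory and arithmetic cost (Theorem 6.3).

The table lists iteration counts when all problem constants other than $d$ are fixed.

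| Setting | [JM24] | Cutting planes | This paper (optimal) |
|---|---|---|---|
| Monotone | $\min\{\epsilon^{-1},d^{2/5}\epsilon^{-4/5}\}$ | $d\log\frac1\epsilon$ | $d\log(1+\frac1{d\epsilon})$ |
| Strongly monotone, Lipschitz Jacobian, $\epsilon\to0$ | $\frac{\log(1/\epsilon)}{\log\log(1/\epsilon)}$ | $d\log\frac1\epsilon$ | $\frac{\log\log(1/\epsilon)}{\log\tau_d}+O(1)$ |

An exponential rate in the number of evaluations, and the order $\tau$ as a local phenomenon, were known. The new parts are the sharp dependence on the dimension, the elementary $O(d^2)$ iteration that attains it, the global doubly exponential bound, and the lower bounds. Section 7 states what remains open.

### 1.1 Overview

Section 3 develops a cutting-plane method with rank-one updates. Section 4 supplies it with extragradient cuts and adds a secant phase for high accuracy. Section 5 derives the rates in the strongly monotone and monotone settings. Section 6 proves the lower bounds.

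## 2 Preliminaries

### 2.1 Assumptions

Norms are Euclidean for vectors and spectral for matrices. The coordinate vectors are $\mathbf e_1,\dots,\mathbf e_d$, and $\mathbb B(z,r)$ is the closed ball. Constants denoted by $c$ or $C$, or hidden in $O(\cdot)$, are absolute.

**Assumption 2.1.** $F$ is monotone and $L_1$-Lipschitz, and it has a zero $z^*$. We write $R=\|z_0-z^*\|$.

**Assumption 2.2.** $\langle F(z)-F(z'),z-z'\rangle\ge\mu\|z-z'\|^2$ for all $z,z'$, where $\mu>0$. We write $\kappa=L_1/\mu$ and $m=\min\{\kappa,d\}$.

**Assumption 2.3.** $\nabla F$ exists and is $L_2$-Lipschitz, where $L_2>0$.

### 2.2 Suboptimality measures and cost

Under Assumption 2.2, $\|z-z^*\|\le\|F(z)\|/\mu$. For a compact set $\mathcal D$, the weak gap is $\mathrm{Gap}(z;\mathcal D)=\max_{z'\in\mathcal D}\langle F(z'),z-z'\rangle$. Monotonicity gives
$$\mathrm{Gap}(z;\mathcal D)\le\|F(z)\|\max_{z'\in\mathcal D}\|z-z'\|.\tag{2}$$
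By convexity, (2) also holds for the function-value gap and the primal-dual gap used in [JM24].

An *iteration* consists of at most two evaluations of $F$ and $O(d^2)$ exact arithmetic operations. Inverting a $d\times d$ matrix counts as $d$ iterations.

We use the fast extragradient (FEG) method of Lee and Kim [LK21].

**Lemma 2.1 [LK21].** *Let $G$ be monotone and $L$-Lipschitz with a zero $w^*$. Define*
$$w_{j+1/2}=\frac{w_0+jw_j}{j+1}-\frac{j\,G(w_j)}{(j+1)L},\qquad w_{j+1}=\frac{w_0+jw_j}{j+1}-\frac{G(w_{j+1/2})}L.$$
*Then $\|G(w_n)\|\le2L\|w_0-w^*\|/n$ for all $n\ge1$.*

*Proof.* Put $g_j=G(w_j)$, $h=G(w_{j+1/2})$ and $V_j=\frac{j^2}{2L}\|g_j\|^2+j\langle g_j,w_j-w_0\rangle$. Expansion gives
$$V_j-V_{j+1}=j(j+1)\langle g_{j+1}-g_j,w_{j+1}-w_j\rangle+\frac{\|jg_j-(j+1)h\|^2-(j+1)^2\|g_{j+1}-h\|^2}{2L}.$$
The two terms are nonnegative by monotonicity and Lipschitz continuity, respectively. Hence $V_n\le0$, and $\frac n{2L}\|g_n\|^2\le\langle g_n,w_0-w_n\rangle\le\langle g_n,w_0-w^*\rangle$. ∎

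## 3 A cutting-plane method with rank-one updates

In this section, $z^*$ is an unknown point in a known ball of radius $D$. At any query $x$, an oracle returns a *cut*, that is, a vector $g\ne0$ with $\langle g,x-z^*\rangle\ge0$. The *depth* of the cut is $\langle g,x-z^*\rangle/\|g\|$. We seek a convex combination of cuts with small average depth, which is an accuracy certificate in the sense of [NOR10]. After translation and scaling, the ball is $\mathbb B(0,\sqrt d)$.

### 3.1 The update rule

The method stores triples $(a_j,x_j,v_j)$ for $j\in\mathcal A$. Here $x_j$ is a past query, $a_j$ is a positive multiple of its cut $g_j$, and $v_j\in\mathbb R^d$. The method also stores a matrix $W$ and a vector $s$. We set
$$B=W+\sum_{j\in\mathcal A}a_jv_j^\top.$$
This matrix does not approximate a Jacobian. Its determinant is a lower estimate of the total weight $\sum_j\|a_j\|$ of the certificate.

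> **Subroutine 1.** Let $\eta=1/250$ and $\theta=1/10$. Start from $\mathcal A=\emptyset$, $W=I$, $s=0$. One iteration is as follows.
>
> 1. If some $\|v_j\|>1$, set $u=v_j/\|v_j\|$ and go to step 3.
> 2. Query the point
> $$x=B^{-\top}\Big(\sum_{j\in\mathcal A}\big(\langle a_j,x_j\rangle-4\|v_j\|^4\big)v_j-W^\top s\Big).\tag{3}$$
> Receive $g$ and set $u=B^{-1}g/\|B^{-1}g\|$.
> 3. *Contraction.* If $\sum_j\|v_j\|^2\langle v_j,u\rangle^2>1$, set $v_j\leftarrow(I-\frac12uu^\top)v_j$ for all $j$ and $W\leftarrow W(I-\frac12uu^\top)$. Then end the iteration.
> 4. *Insertion.* Let $a=\eta Bu$ and $\xi_j=-\eta\langle v_j,u\rangle$. Set $a_j\leftarrow(1+\xi_j)a_j$ and $v_j\leftarrow v_j/(1+\xi_j)$ for all $j$. Set $s\leftarrow s+\eta Wu$ and store $(a,x,\theta u)$.
> 5. *Deletion.* Write $B$ as a sum of terms $pq^\top$: one term $a_jv_j^\top$ for each stored triple, and one term $\mathbf e_i(W^\top\mathbf e_i)^\top$ for each nonzero row of $W$. If there are more than $10^5d$ terms, delete one with the smallest value of $q^\top B^{-1}p$.
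>
> Output the weights $\omega_j=\|a_j\|/\sum_{i\in\mathcal A}\|a_i\|$.

If step 1 jumps to step 3, the test there succeeds. Steps 3 and 4 act on $B$ as space dilations in the sense of Shor [Sho70]. The use of a log-determinant potential and the removal of low-leverage cuts follow Vaidya [Vai96]. Unlike his method, Subroutine 1 never recenters a barrier.

### 3.2 From the potential to the depth

Let $\mathcal A^+$ index all triples ever stored. A deleted triple keeps its last value of $a_j$. Define
$$\Gamma=\sum_{j\in\mathcal A^+}\langle a_j,x_j\rangle+\frac12\|s\|^2,\qquad\Phi=\log\det B-\sum_{j\in\mathcal A}\|v_j\|^4-\Gamma.$$
Initially $\Phi=0$. The query (3) is chosen so that the first-order changes of the last two terms cancel, whatever cut is returned.

**Lemma 3.1.** *Throughout the run, $\det B>0$, $\|W\|\le1$, $\|v_j\|\le2$, $s=\sum_{j\in\mathcal A^+}a_j$, and each $a_j$ is a positive multiple of $g_j$. Every iteration increases $\Phi$ by at least $10^{-4}$.*

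*Proof.* We treat the three operations in turn.

*Contraction.* The matrix $B$ becomes $B(I-\frac12uu^\top)$, so its determinant is halved. The value of $\Gamma$ is unchanged, and $\|W\|$ does not increase. Each $\|v_j\|^2$ drops by $\frac34\langle v_j,u\rangle^2$, so $\|v_j\|^4$ drops by at least $\frac34\|v_j\|^2\langle v_j,u\rangle^2$. Thus $\Phi$ gains at least $\frac34-\log2>0.05$.

*Insertion.* Here all $\|v_j\|\le1$. Hence $|\xi_j|\le\eta$, and the failed test in step 3 gives $\sum_j\|v_j\|^4\langle v_j,u\rangle^2\le1$. The new $v_j$ have norm at most $1/(1-\eta)\le2$, and $a$ is a positive multiple of $g$.

The products $a_jv_j^\top$ do not change. So $B$ becomes $B(I+\eta\theta uu^\top)$, and $\log\det B$ gains $\log(1+\eta\theta)$. The definition of $B$ gives
$$a+\sum_j\xi_ja_j=\eta Wu,$$
so the formula for $s$ is preserved. In terms of the values before the update,
$$\Delta\Gamma=\eta\Big\langle u,\;B^\top x-\sum_j\langle a_j,x_j\rangle v_j+W^\top s\Big\rangle+\frac{\eta^2}2\|Wu\|^2.$$
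For $|\xi|\le\eta$ we have $(1+\xi)^{-4}\le1-4\xi+11\xi^2$. Therefore
$$\Delta\Big(\sum_j\|v_j\|^4\Big)\le\theta^4+4\eta\Big\langle u,\sum_j\|v_j\|^4v_j\Big\rangle+11\eta^2.$$
By (3), the terms linear in $\eta$ in these two displays add up to zero. Hence
$$\Delta\Phi\ge\log(1+\eta\theta)-\theta^4-11.5\,\eta^2>1.15\cdot10^{-4}.$$

*Deletion.* The numbers $q^\top B^{-1}p$ sum to $\operatorname{tr}(B^{-1}B)=d$, so the smallest is below $10^{-5}$. Deleting that term multiplies $\det B$ by $1-q^\top B^{-1}p>1-10^{-5}$. It leaves $\Gamma$ unchanged and increases neither $\sum_j\|v_j\|^4$ nor $\|W\|$. The loss is below $1.1\cdot10^{-5}$, and it occurs only after an insertion. ∎

**Proposition 3.2.** *After $k\ge10^4d$ iterations, the weights are well defined and, in the original scale,*
$$\sum_{j\in\mathcal A}\omega_j\frac{\langle g_j,x_j-z^*\rangle}{\|g_j\|}\le\frac{4D}{\sqrt d}\exp\Big(-\frac k{10^4d}\Big).$$

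*Proof.* We work in the scale $D=\sqrt d$. Let $S=\sum_{j\in\mathcal A}\|a_j\|$ and $\gamma=\Gamma+d/2$. Every cut has nonnegative depth, so
$$0\le\sum_{j\in\mathcal A}\langle a_j,x_j-z^*\rangle\le\sum_{j\in\mathcal A^+}\langle a_j,x_j-z^*\rangle=\Gamma-\tfrac12\|s\|^2-\langle s,z^*\rangle\le\gamma.$$
It therefore suffices to bound $\gamma/S$.

The singular values of $B$ sum to at most $d+2S$. By the AM–GM inequality, $\det B\le(1+2S/d)^d$. Lemma 3.1 gives $\log\det B\ge10^{-4}k+\Gamma$. With $E=\exp(\frac k{10^4d}-\frac12)>1$, we obtain
$$1+2S/d\ge Ee^{\gamma/d}>1+E\gamma/d.$$
Thus $S>0$ and $\gamma/S<2/E$. Since $2\sqrt e<4$, the claim follows. ∎

### 3.3 Implementation details

At most $10^5d+1$ terms are stored. Each change of $B$ has rank one. We maintain $B^{-1}$ and all vectors $B^{-1}a_j$ by the Sherman–Morrison formula. Every iteration then takes $O(d^2)$ operations in the worst case.

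**Remark 3.1.** Suppose a convex subset of $\mathbb B(0,D)$ contains a ball of radius $\delta$. Every separating hyperplane has depth at least $\delta$ with respect to the center of that ball. So Subroutine 1 finds a point of the set in $O(d\log(2+D/(\delta\sqrt d)))$ iterations. This attains the $O(d^2)$ cost per cut of [JLSW20] without randomization or fast matrix multiplication.

## 4 Algorithms for monotone equations

### 4.1 Proximal extragradient cuts

The relative error condition of the hybrid proximal extragradient framework [SS99], which also underlies [JM24], produces deep cuts.

**Lemma 4.1.** *Let $G$ be $\lambda$-strongly monotone with zero $w^*$, and let $g=G(y)$. If*
$$\|g-\Lambda(x-y)\|\le\tfrac\Lambda2\|x-y\|\tag{4}$$
*for some $\Lambda>0$, then $\langle g,x-w^*\rangle\ge\sqrt{2\lambda/\Lambda}\,\|g\|\,\|y-w^*\|$.*

*Proof.* Squaring (4) gives $\langle g,x-y\rangle\ge\|g\|^2/(2\Lambda)$. Add $\langle g,y-w^*\rangle\ge\lambda\|y-w^*\|^2$ and apply the AM–GM inequality. ∎

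If $g=0$, then $y=w^*$ and we can stop. Suppose each cut comes with a point $y_j$ and has depth at least $\beta\|y_j-w^*\|$. Then Proposition 3.2 gives, for $k\ge10^4d$,
$$\Big\|\sum_j\omega_jy_j-w^*\Big\|\le\frac{4D}{\beta\sqrt d}\exp\Big(-\frac k{10^4d}\Big).\tag{5}$$
If $G$ is $L$-Lipschitz, the extragradient point $y=x-G(x)/(2L)$ satisfies (4) with $\Lambda=2L$. So (5) holds with $\beta=\sqrt{\lambda/L}$.

> **Algorithm 2.** Given $\lambda\in(0,L_1]$, let $G(z)=F(z)+\lambda(z-z_0)$, $L=L_1+\lambda$ and $K=L/(\lambda d)$.
>
> If $K\le1$, return the result of $\lceil L/\lambda\rceil$ FEG steps on $G$ from $z_0$. Otherwise:
>
> 1. Run $d$ FEG steps on $G$ from $z_0$ to get $w'$. Set $D=\|G(w')\|/\lambda$.
> 2. Run $\lceil10^4d\log(8K^{5/2})\rceil$ iterations of Subroutine 1 on $\mathbb B(w',D)$ with extragradient cuts. Set $w''=\sum_j\omega_jy_j$.
> 3. Return the result of $d$ FEG steps on $G$ from $w''$.

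**Proposition 4.2.** *Under Assumption 2.1, Algorithm 2 takes at most $Cd\log(1+\frac{L_1}{\lambda d})$ iterations. Its output satisfies $\|F(z)\|\le5\lambda R$ and $\|z-z_0\|\le3R$.*

*Proof.* Let $w^*$ be the zero of $G$. Monotonicity of $F$ gives $\langle z_0-w^*,w^*-z^*\rangle\ge0$, and hence $\|w^*-z_0\|\le R$.

We claim that $\|G(z)\|\le2\lambda R$. For $K\le1$, this is Lemma 2.1. For $K>1$, Lemma 2.1 and strong monotonicity give $\|w'-w^*\|\le D\le2KR$. Since $\beta\sqrt d=K^{-1/2}$, inequality (5) gives
$$\|w''-w^*\|\le\frac{4\sqrt K\cdot2KR}{8K^{5/2}}=\frac RK.$$
Lemma 2.1 then gives $\|G(z)\|\le2LR/(Kd)=2\lambda R$.

It follows that $\|z-w^*\|\le2R$ and $\|z-z_0\|\le3R$. Also, $\|F(z)\|\le\|G(z)\|+\lambda\|z-z_0\|\le5\lambda R$. In both cases the iteration count is $O(d\log(1+K))$, and $K\le2L_1/(\lambda d)$. ∎

### 4.2 Secant phase

Near the solution we use Wolfe's method [Wol59]. We displace each iterate along a coordinate direction by slightly more than its error. This keeps the interpolation well conditioned at no extra evaluation. Coordinate probes serve a similar purpose in [Pol74].

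> **Subroutine 3.** The input is a point $w$ and a bound $\varrho\ge\|w-z^*\|$ with $\varrho>0$. Set $\bar r=128\sqrt d\,\varrho$ and $w_0=\dots=w_d=w$. Set
> $$r_0=\dots=r_{d-1}=\bar r/4,\qquad r_d=\bar r/16,\qquad r_{k+1}=r_kr_{k-d}/\bar r\quad(k\ge d).$$
> For $k=0,1,\dots$, evaluate $F$ at $x_k=w_k+r_k\mathbf e_{i(k)}$, where $i(k)=1+(k\bmod d)$. If $k\ge d$, solve
> $$\sum_{j=k-d}^k\alpha_jF(x_j)=0,\qquad\sum_{j=k-d}^k\alpha_j=1,\tag{6}$$
> and set $w_{k+1}=\sum_j\alpha_jx_j$.

One column of the system (6) changes per step. After the first inversion, each step therefore costs one evaluation and $O(d^2)$ operations.

**Lemma 4.3.** *Suppose Assumptions 2.2 and 2.3 hold and $5120\,dL_2\varrho\le\mu$. Then (6) is always nonsingular, and $\|w_k-z^*\|\le16\varrho\cdot4^{-\tau^{k-d}}$ for all $k\ge0$.*

*Proof.* We show by induction that $\|w_k-z^*\|\le r_k/(8\sqrt d)$. This holds for $k\le d$. Suppose it holds up to some $k\ge d$, and let $j$ range over $k-d,\dots,k$. Note that $4r_k\le r_j\le r_{k-d}$ for $j<k$.

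Let $J=\nabla F(z^*)$ and $E_j=J^{-1}F(x_j)-(x_j-z^*)$. We have $\|J^{-1}\|\le1/\mu$, $\|x_j-z^*\|\le\frac98r_j$ and $L_2/\mu\le1/(40\sqrt d\,\bar r)$. Hence
$$\|E_j\|\le\frac{L_2}{2\mu}\cdot\frac{81}{64}r_j^2\le\frac{r_j^2}{60\sqrt d\,\bar r}.$$
So $J^{-1}F(x_j)=r_j(\mathbf e_{i(j)}+\zeta_j)$ with $\|\zeta_j\|_1\le\sqrt d\|\zeta_j\|\le\frac14$.

Suppose $\sum_j\alpha_jF(x_j)=0$. The indices $i(j)$ with $j<k$ are distinct, so taking $\ell_1$ norms gives
$$\tfrac34\sum_{j<k}|\alpha_j|r_j\le\tfrac54|\alpha_k|r_k.$$
Consequently $\sum_{j<k}|\alpha_j|\le\frac5{12}|\alpha_k|$ and $|\sum_j\alpha_j|\ge\frac7{12}|\alpha_k|$. The homogeneous version of (6) thus has only the zero solution. The solution of (6) satisfies $|\alpha_k|\le\frac{12}7$ and $\sum_j|\alpha_j|r_j\le5r_k$. Therefore
$$\|w_{k+1}-z^*\|=\Big\|\sum_j\alpha_jE_j\Big\|\le\frac{5r_kr_{k-d}}{60\sqrt d\,\bar r}\le\frac{r_{k+1}}{8\sqrt d}.$$

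Finally, $n_k=\log_4(\bar r/r_k)$ satisfies $n_k\ge1$ for $k\le d$ and $n_{k+1}=n_k+n_{k-d}$ for $k\ge d$. By induction, $n_k\ge\tau^{k-d}$. ∎

## 5 Convergence rates and complexity analysis

### 5.1 Strongly monotone setting

**Theorem 5.1.** *Suppose Assumptions 2.1 and 2.2 hold.*

*(a) (Linear convergence) For $\epsilon\in(0,\frac12]$, a method that knows only $\mu$ and $L_1$ finds a point with $\|z-z^*\|\le\|F(z)\|/\mu\le\epsilon R$ in $O(m\log\frac\kappa{m\epsilon})$ iterations.*

*(b) (Superlinear convergence) Suppose also that Assumption 2.3 holds, and that $L_2$ and a bound $D\ge R$ are known. Let $\rho=L_2D/\mu$. There is a method that satisfies*
$$\|z_k-z^*\|\le\frac D{1+\rho}\,4^{-\tau^{k-k_0}}\quad\text{for all }k\ge k_0,\qquad k_0=O\big(d+m\log(2+\rho)\big).$$
*After iteration $k_0$, it uses one evaluation per iteration.*

Part (a) replaces the factor $\kappa$ in the linear rate of [JM24] by $\min\{\kappa,d\}$, after $O(m\log(\kappa/m))$ initial iterations. In part (b), $k_0=O(d\log(2+\rho))$ regardless of the condition number. By comparison, the bound of [JM24] reaches a constant contraction per iteration only for $k\gtrsim\kappa^2M$.

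*Proof of (a).* Suppose $\kappa\le d$. By Lemma 2.1, $\lceil4\kappa\rceil$ FEG steps from $z$ give a point $z^+$ with $\|z^+-z^*\|\le\|F(z^+)\|/\mu\le\frac12\|z-z^*\|$. We repeat this $\lceil\log_2(1/\epsilon)\rceil$ times. If $\kappa>d$, we apply Proposition 4.2 with $\lambda=\epsilon\mu/5$. ∎

*Proof of (b).* Forward differences with step $h=\mu/(8\sqrt dL_2)$ approximate the Jacobian at any point to within $\sqrt dL_2h/2=\mu/16$. They use $d+1$ evaluations. We proceed in three steps.

**Step 1.** We find $w$ with $\|w-z^*\|\le\varrho_1:=D/(16(1+\rho))$ in $O(m\log(2+\rho))$ iterations. For $\kappa\le d$, part (a) does this.

For $\kappa>d$, let $J$ be the difference approximation at $z_0$, and let $\Lambda=2\mu(1+7\rho)$. Then $J+J^\top\succeq0$, and $\|\nabla F-J\|\le\Lambda/2$ on $\mathbb B(z_0,7D)$. We run Subroutine 1 on $\mathbb B(z_0,D)$ with the following cuts.

- If $\|x-z_0\|>2D$, take $g=x-z_0$ and $y=z_0$. The depth is at least $D\ge\|y-z^*\|$.
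- Otherwise, take $y=x-(J+\Lambda I)^{-1}F(x)$ and $g=F(y)$. This is the step of [JM24] with a frozen matrix.

In the second case, $F(x)=(J+E)(x-z^*)$ for some $E$ with $\|E\|\le\Lambda/2$. Since $J+J^\top\succeq0$, we have $\|(J+\Lambda I)^{-1}J\|\le1$ and $\|(J+\Lambda I)^{-1}\|\le1/\Lambda$. Hence $\|y-x\|\le\frac32\cdot3D$, and $y\in\mathbb B(z_0,7D)$. Moreover,
$$g-\Lambda(x-y)=F(y)-F(x)-J(y-x),$$
so (4) holds. Thus (5) applies with $\beta=(1+7\rho)^{-1/2}$, and $O(d\log(2+\rho))$ iterations suffice.

**Step 2.** Let $J$ now be the difference approximation at $w$. Then $\|J^{-1}\|\le16/(15\mu)$. On $\mathbb B(z^*,\varrho_1)$ we have $\|\nabla F-J\|\le\mu/16+2L_2\varrho_1\le3\mu/16$. So each step $w\leftarrow w-J^{-1}F(w)$ divides the error by at least $5$. After $O(\log(2d))$ steps, the error is at most $\varrho=D/(5120\,d(1+\rho))$.

**Step 3.** This $\varrho$ satisfies the hypothesis of Lemma 4.3. Running Subroutine 3 gives the stated bound. ∎

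**Remark 5.1.** Doubly exponential convergence does not require knowledge of $L_2$ or $D$. Given a budget $k$, spend half of it on part (a) to obtain $w$. Spend the other half on Subroutine 3 with $\varrho=\|F(w)\|/\mu$, and project its output onto $\mathbb B(w,\varrho)$. If (6) is singular, return $w$.

The ball contains $z^*$, so the linear rate is retained. Once $k\ge C(d+m\log(\kappa d(2+L_2R/\mu)))$, the hypothesis of Lemma 4.3 holds. The error is then at most $R\,4^{-\tau^{k/3}}$.

### 5.2 Monotone setting

**Theorem 5.2.** *Suppose Assumption 2.1 holds. A method that knows only $L_1$ returns, within any budget of $k\ge1$ iterations, a point $z_k$ with*
$$\|F(z_k)\|\le\frac{5L_1R}{d\,(e^{k/(Cd)}-1)}.$$
*For every compact set $\mathcal D\ni z^*$, it also satisfies*
$$\mathrm{Gap}(z_k;\mathcal D)\le\frac{20L_1\max_{z\in\mathcal D}\|z_0-z\|^2}{d\,(e^{k/(Cd)}-1)}.$$

*Proof.* Take $C$ from Proposition 4.2 and set $\lambda=L_1/(d(e^{k/(Cd)}-1))$. If $\lambda\le L_1$, run Algorithm 2. Otherwise return $z_0$, for which $\|F(z_0)\|\le L_1R\le\lambda R$. In both cases, $\|F(z_k)\|\le5\lambda R$ and $\|z_k-z_0\|\le3R$. The gap bound follows from (2), because $R\le\max_{z\in\mathcal D}\|z_0-z\|$. ∎

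Running the method with budgets $1,2,4,\dots$ removes the need to know $k$, at the price of replacing $C$ by $4C$. Unlike the monotone result of [JM24], Theorem 5.2 does not use Assumption 2.3.

## 6 Lower bounds

We now allow an arbitrary deterministic method with unlimited computation. It knows all class parameters and a bound $D\ge\|z_0-z^*\|$. It may query and output any points.

### 6.1 Optimality of the linear rates

We use the cube-bisection adversary of [NY83], with offsets and local smoothing as in [GN15]. The new ingredient is a monotone operator that gives priority to earlier cuts. It keeps the condition number at $O(n)$ over arbitrarily many rounds of bisection.

**Lemma 6.1.** *Let $n\ge1$ and $P\ge0$ be integers. For every method that makes at most $Pn$ queries in $\mathbb R^n$, there are two operators that give it identical answers and have the following properties.*

- *They are $\frac1n$-strongly monotone and $515$-Lipschitz.*
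- *Their Jacobians are $32960\,n^{3/2}8^P$-Lipschitz.*
- *Their zeros have the form $c\pm8^{-P}\mathbf 1$ and have norm at most $\frac87\sqrt n$.*

*Proof.* **Step 1: the family.** Let $r_p=8^{-p}$, $c^0=0$ and $b_0=0$. For $p=0,\dots,P$, fix a sign vector $\sigma^p\in\{\pm1\}^n$ and an ordering $i_{p,1},\dots,i_{p,n}$ of the coordinates. Put
$$c^{p+1}=c^p+r_p\sigma^p,\qquad b_{p+1}=b_p+4r_p^2,\qquad Q_p(x)=\frac{\|x-c^p\|^2}{2n}+b_p.$$
For $p\le P$, block $p$ consists of the $2n$ functions
$$Y_{p,l,\pm}(x)=Q_p(x)\pm8r_p(x-c^{p+1})_{i_{p,l}}-\frac{l\,r_p^2}{4n},$$
listed in increasing order of $l$, with $+$ before $-$. Block $P+1$ consists of the single function $Q_{P+1}$.

Let $f_p$ be the maximum of the functions in block $p$. Define $\nu=\nu(x)$ as the unique solution of
$$\sum_{p=0}^{P+1}\frac{(f_p(x)-\nu)_+}{r_p^2}=1.\tag{7}$$
For a function $Y_a$ in block $p$, let
$$S_a=r_p^{-2}\Big(\max_{b\le a}Y_b-\nu\Big)_+,\qquad\pi_a=S_a-S_{a-1}.$$
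Here $b$ runs over block $p$, and $S_{a-1}=0$ for the first function of a block. The weights $\pi_a$ are nonnegative and sum to one by (7). Also,
$$Y_a-r_p^2S_a\le\nu,\quad\text{with equality whenever }\pi_a>0.\tag{8}$$
We define
$$F(x)=\sum_a\pi_a(x)\nabla Y_a(x)=\frac xn+\sum_a\pi_a(x)h_a,$$
where the vectors $h_a=\nabla Y_a(x)-x/n$ are constant.

**Step 2: at most two blocks are active locally.** Call block $p$ *inactive* if $f_p\le\nu$. Its weights then vanish. For $p\le P$, let $t_p=\|x-c^{p+1}\|_\infty/r_p$. The triangle inequality gives $t_{p+1}\ge8t_p-1$ for $p<P$. Direct estimates give
$$\frac{f_p-Q_p}{r_p^2}\in\big[8t_p-\tfrac14,\,8t_p\big],\qquad\Big|\frac{Q_p-Q_{p+1}}{r_p^2}+\frac72\Big|\le t_p,\qquad\frac{f_{p+1}-Q_{p+1}}{r_p^2}\in\big[-\tfrac1{256},\,t_p+\tfrac18\big].$$
Combining them,
$$6t_p-4\le(f_p-f_{p+1})/r_p^2\le9t_p-3.$$
By (7), $\nu\ge f_q-r_q^2$ for every $q$. We obtain two facts.

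- (O) If $t_p\ge5/6$, all blocks after $p$ are inactive. Indeed, for $p\le q\le P$ we have $t_q\ge5/6$, so $f_{q+1}\le f_q-r_q^2\le\nu$.
- (I) If $t_p\le0.3$, block $p$ is inactive. Indeed, $f_p\le f_{p+1}-r_{p+1}^2\le\nu$.

Given $x$, let $p$ be the first index with $t_p>1/4$, or $p=P+1$ if there is none. If $p<P$, then $t_{p+1}>1$. By (O) and (I), only blocks $p$ and $p+1$ can be active in a neighborhood of $x$.

If $t_P\le1/4$, then all $t_p\le1/4$, and only block $P+1$ is active. So $F(x)=(x-c^{P+1})/n$ whenever $\|x-c^{P+1}\|_\infty\le r_P/4$.

**Step 3: monotonicity and Lipschitz continuity.** Let $\Delta$ denote the difference of values at two points, and put $H=\sum_a\Delta\pi_ah_a$. Let $\pi^p$ be the weight vector of block $p$ and $M_p$ its sum. Since $\sum_a\Delta\pi_a=0$, we have $\langle H,\Delta x\rangle=\sum_a\Delta\pi_a\Delta Y_a$. Applying (8) at both points gives
$$\langle H,\Delta x\rangle\ge\sum_pr_p^2\sum_{a\in\text{block }p}\Delta\pi_a\,\Delta S_a=\frac12\sum_pr_p^2\big(\|\Delta\pi^p\|^2+(\Delta M_p)^2\big).\tag{9}$$
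The equality holds because the $S_a$ are partial sums of the $\pi_a$. Hence $F$ is $\frac1n$-strongly monotone.

Suppose only blocks $p$ and $p+1$ are active at the two points. Then $\Delta M_{p+1}=-\Delta M_p$. Since $\|c^{p+1}-c^p\|/n\le r_p$,
$$\|H\|\le8\sqrt2\,r_p\|\Delta\pi^p\|+8\sqrt2\,r_{p+1}\|\Delta\pi^{p+1}\|+r_p|\Delta M_p|.$$
The Cauchy–Schwarz inequality and (9) give $\|H\|^2\le514\langle H,\Delta x\rangle$. By Step 2, $F$ is $515$-Lipschitz near every point, and hence globally.

**Step 4: smoothing.** Let $\bar F(x)=\mathbb E\,F(x+U)$, where $U$ is uniform on $[-\varsigma,\varsigma]^n$ and $\varsigma=r_P/(64n)$. The constants $\frac1n$ and $515$ are preserved. By Step 2, the zero is still $c^{P+1}$, and $\|c^{P+1}\|\le\frac87\sqrt n$.

Shifting the density of $U$ by $h$ changes it by at most $\|h\|_1/\varsigma$ in $L^1$. So $\nabla\bar F$ is Lipschitz with constant $515\sqrt n/\varsigma=32960\,n^{3/2}8^P$.

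**Step 5: the adversary.** Let $x$ be query number $pn+l$, where $0\le p<P$ and $1\le l\le n$. Among the coordinates not yet used in block $p$, choose $i=i_{p,l}$ to maximize $|x_i-c_i^p|$. Choose $\sigma_i^p$ so that $|x_i-c_i^{p+1}|=|x_i-c_i^p|+r_p$. Whatever signs are chosen later, $|x_j-c_j^{p+1}|\le|x_i-c_i^{p+1}|$ for every unused coordinate $j$.

Consider any $x'$ with $\|x'-x\|_\infty\le\varsigma$. Since $16r_p\varsigma\le r_p^2/(4n)$, no later function in block $p$ exceeds $\max_\pm Y_{p,l,\pm}(x')$. These later functions therefore have zero weight and do not affect $f_p(x')$. Also $t_p(x')\ge5/6$, so all later blocks are inactive by (O). Thus $\bar F(x)$ depends only on the choices already made, and the adversary can answer.

After the last query, complete the blocks before $P$ arbitrarily. Both choices $\sigma^P=\pm\mathbf 1$ are consistent with all answers. ∎

**Theorem 6.2.** *The following hold for every deterministic method.*

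*(a) For all $k,d\ge1$, there is an operator satisfying Assumption 2.1 for which the output $z$ after $k$ evaluations has*
$$\|F(z)\|\ge\frac{L_1D\;8^{-\lceil k/d\rceil}}{600\min\{k,d\}},\qquad\mathrm{Gap}\big(z;\mathbb B(z_0,2D)\big)\ge\frac{L_1D^2\,64^{-\lceil k/d\rceil}}{2700\min\{k,d\}}.$$
*If Assumption 2.3 is also imposed with a prescribed $L_2$, there is still an operator with $\|F(z)\|\ge c\min\{L_1D/d,\;L_2D^2/d^3\}\,64^{-\lceil k/d\rceil}$.*

*(b) Let $d\ge3$, $\kappa\ge515$ and $\epsilon\le1/10$. Under Assumptions 2.1 and 2.2, guaranteeing $\|z-z^*\|\le\epsilon D$ takes $\Omega(m\log\frac\kappa{m\epsilon})$ evaluations.*

*(c) Let $\kappa\ge515$ and $\rho=L_2D/\mu\ge Cm^4$. Under Assumptions 2.1–2.3, guaranteeing $\|z-z^*\|\le D/\rho$ takes $\Omega(m\log\rho)$ evaluations.*

The residual bound in (a) is at least $L_1D/(1000\,d(e^{5k/d}-1))$, which matches Theorem 5.2. Part (b) matches Theorem 5.1(a). Part (c) shows that the term $m\log\rho$ in $k_0$ cannot be removed.

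*Proof.* For $n\le d$, extend the operators of Lemma 6.1 by $u\mapsto u/n$ on the remaining coordinates. Rescale them to $z\mapsto\mu ns\,\bar F((z-z_0)/s)$ with $s=7D/(8\sqrt n)$. They become $\mu$-strongly monotone, and they belong to the class whenever
$$L_1\ge515\,n\mu,\qquad L_2\ge4\cdot10^4\,n^38^P\mu/D.\tag{10}$$
For one of the two operators, the output after at most $Pn$ queries satisfies
$$\|z-z^*\|\ge\tfrac78\,8^{-P}D.\tag{11}$$

(a) Take $n=\min\{k,d\}$, $P=\lceil k/d\rceil$ and $\mu=L_1/(515n)$. The residual bound follows from (11) and $\|F(z)\|\ge\mu\|z-z^*\|$.

For the gap, let $z'$ be the point of the segment $[z^*,z]$ at distance $h=\frac7{16}8^{-P}D$ from $z^*$. Then $z'\in\mathbb B(z_0,2D)$, and
$$\langle F(z'),z-z'\rangle\ge\langle F(z'),z'-z^*\rangle\ge\mu h^2.$$
When $L_2$ is prescribed, take instead the largest $\mu$ allowed by (10).

(b) Take $n=\min\{d,\lfloor\kappa/515\rfloor\}\ge m/1030$. Then (11) gives the bound $\Omega(m\log\frac1\epsilon)$. It remains to prove the bound $\Omega(d\log\frac\kappa d)$ when $\kappa/d$ exceeds a large constant.

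Apply Lemma 6.1 with $n=d-2$, and let $\ell=\frac\pi28^P$. Define
$$\phi(x)=\sqrt n\,(\cos\psi,\sin\psi),\qquad\psi=\ell\,\mathbf 1^\top x/n,\qquad\tilde F(x,u)=\Big(\bar F(x),\;\frac{u-\phi(x)}{n\ell^2}\Big).$$
The map $\phi$ is $\ell$-Lipschitz. So $\tilde F$ is $517$-Lipschitz and, by Young's inequality, $\frac1{2n\ell^2}$-strongly monotone. Its condition number is at most $2600\,n\,64^P$.

Since $\phi$ is fixed in advance, the two operators remain indistinguishable after $Pn$ queries. The values of $\phi$ at $c\pm8^{-P}\mathbf 1$ are antipodal. Hence the two zeros of $\tilde F$ are at least $2\sqrt n$ apart, and both have norm at most $2\sqrt n$. After rescaling, the error is at least $D/2$ for one of them. Take the largest $P$ with $2600\,n\,64^P\le\kappa$.

(c) Take $n=\min\{d,\lfloor\kappa/515\rfloor\}$ and the largest $P$ allowed by (10). Then $P=\Omega(\log\rho)$, and the right side of (11) exceeds $D/\rho$. ∎

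### 6.2 Optimality of the superlinear order

**Theorem 6.3.** *Let $\kappa\ge3$ and $D\ge\mu/L_2$. For every deterministic method, there is an operator satisfying Assumptions 2.1–2.3 for which the queries obey*
$$\|x_k-z^*\|\ge\frac\mu{L_2}\,2^{-\tau^{k+8d}}\qquad\text{for all }k\ge1.$$

An output can be treated as one more query. Together with Theorem 5.1(b), this shows that the optimal number of evaluations is
$$\frac{\log\log(1/\epsilon)}{\log\tau_d}+O(1)\qquad\text{as }\epsilon\to0,$$
where the $O(1)$ term depends on the other parameters.

*Proof.* Rescale so that $\mu=L_2=1$ and $z_0=0$. Put $\delta_j=1$ for $j\le0$ and $\delta_{k+1}=2^{-k-8}\delta_k\delta_{k-d}$ for $k\ge0$. We build operators $F_k$ with zeros $c_k$, starting from $F_0(z)=2z$ and $c_0=0$.

When $x_{k+1}$ is queried, choose an affine function $\ell_{k+1}$ with unit gradient that vanishes at the last $\min\{k+1,d\}$ queries. Choose $c_{k+1}$ with
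$$\|c_{k+1}-c_k\|=2\delta_{k+1},\qquad|\ell_{k+1}(c_{k+1})|\ge2\delta_{k+1}.$$
Since $2\sum_{i>j}\delta_i\le\delta_j$ for $j\ge0$, all $c_i$ lie in the unit ball, and
$$\|c_i-x_j\|\ge|\ell_j(c_i)|\ge\delta_j\qquad\text{for all }i\ge j\ge1.\tag{12}$$
With $\ell_0\equiv1$, define
$$\phi_k(z)=\frac{\ell_k(z)}{\ell_k(c_{k+1})}\Big(1-\frac{\|z-c_{k+1}\|^2}{\delta_{k-d}^2}\Big)_+^2,\qquad F_{k+1}(z)=F_k(z)-\phi_k(z)F_k(c_{k+1}).$$
Answer with $F_{k+1}(x_{k+1})$. By construction, $F_{k+1}(c_{k+1})=0$.

The earlier answers do not change. The first factor of $\phi_k$ vanishes at $x_j$ for $k-d<j\le k$. By (12), the second factor vanishes at $x_j$ for $j\le k-d$.

We next check that the operators stay in the class. On the support of $\phi_k$, the first factor has absolute value at most $2\delta_{k-d}/\delta_k$ and gradient norm at most $1/\delta_k$. The second factor has gradient norm at most $2/\delta_{k-d}$, and its gradient is $8/\delta_{k-d}^2$-Lipschitz. Hence $\|\nabla\phi_k\|\le5/\delta_k$, and $\nabla\phi_k$ is $20/(\delta_k\delta_{k-d})$-Lipschitz.

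If $\|\nabla F_k-2I\|\le1$, then $\|F_k(c_{k+1})\|\le6\delta_{k+1}$. In that case $\nabla F_{k+1}-\nabla F_k$ has norm at most $30\cdot2^{-k-8}$ and Lipschitz constant at most $120\cdot2^{-k-8}$. Both series sum to less than one.

By induction, every $F_k$ satisfies $\|\nabla F_k-2I\|\le1$ and has a $1$-Lipschitz Jacobian. So does the limit $F$. Its zero is $z^*=\lim c_k$, and (12) gives $\|x_k-z^*\|\ge\delta_k$.

It remains to bound $\delta_k$. The numbers $n_k=\log_2(1/\delta_k)+k+d+9$ satisfy $n_{k+1}=n_k+n_{k-d}$ for $k\ge0$, and $n_j\le d+9$ for $-d\le j\le0$. Hence $n_k\le(d+9)\tau^{k+d}$.

Bernoulli's inequality gives $\tau^d-1\ge d(\tau-1)=d\tau^{-d}$. So $\tau^{2d}\ge d$ and $\tau^d\ge1.6$, which gives $\tau^{7d}\ge10d\ge d+9$. Therefore $\log_2(1/\delta_k)\le\tau^{k+8d}$. ∎

## 7 Conclusion

For Lipschitz monotone and strongly monotone equations, we determined the deterministic evaluation complexity up to absolute constants, including its dependence on the dimension. With a Lipschitz Jacobian, we determined the exact optimal order of convergence. All these rates are attained with $O(d^2)$ operations per iteration.

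Some questions remain open.

- With a prescribed $L_2$, the length of the initial phase is not determined in every regime. In the strongly monotone setting, our bounds on it match up to a constant factor and an additive $O(d+m\log m)$. In the monotone setting, the bounds match when $L_2D\ge d^2L_1$. For smaller $L_2$, the decay $e^{-\Theta(k/d)}$ is still optimal, but the best prefactor is open.
- The lower bounds do not cover randomized methods or the subclass of gradient operators.
- Our constants are large and have not been optimized. Unlike [JM24], our methods do not exploit sparsity or an accurate initial Jacobian estimate.

## References

[Bre73] R. P. Brent. Some efficient algorithms for solving systems of nonlinear equations. *SIAM J. Numer. Anal.* 10, 1973.

[CLZ25] L. Chen, C. Liu, J. Zhang. Second-order min-max optimization with lazy Hessians. *ICLR*, 2025.

[GN15] C. Guzmán, A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. *J. Complexity* 31, 2015.

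[GSW06] A. Griewank, S. Schlenkrich, A. Walther. A quasi-Newton method with optimal R-order without independence assumption. Preprint, 2006.

[HKS99] Z. Huang, L. Khachiyan, K. Sikorski. Approximating fixed points of weakly contracting mappings. *J. Complexity* 15, 1999.

[Jan79] J. Jankowska. Theory of multivariate secant methods. *SIAM J. Numer. Anal.* 16, 1979.

[JLSW20] H. Jiang, Y. T. Lee, Z. Song, S. C.-W. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. *STOC*, 2020.

[JM24] R. Jiang, A. Mokhtari. Online learning guided quasi-Newton methods with global non-asymptotic convergence. arXiv:2410.02626, 2024.

[JR26] U. Jang, E. K. Ryu. Higher-order derivatives do not accelerate the computation of fixed points. arXiv:2607.05947, 2026.

[LK21] S. Lee, D. Kim. Fast extra gradient methods for smooth structured nonconvex-nonconcave minimax problems. *NeurIPS*, 2021.

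[LSW15] Y. T. Lee, A. Sidford, S. C.-W. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. *FOCS*, 2015.

[MP26] A. Mokhtari, F. Patitucci. Improved gradient complexity for quasi-Newton proximal extragradient methods via certified curvature reuse. arXiv:2610.40608, 2026.

[Nem92] A. S. Nemirovsky. Information-based complexity of linear operator equations. *J. Complexity* 8, 1992.

[NOR10] A. Nemirovski, S. Onn, U. G. Rothblum. Accuracy certificates for computational problems with convex structure. *Math. Oper. Res.* 35, 2010.

[NY83] A. S. Nemirovsky, D. B. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.

[OR70] J. M. Ortega, W. C. Rheinboldt. *Iterative Solution of Nonlinear Equations in Several Variables*. Academic Press, 1970.

[Pol74] E. Polak. A globally converging secant method with applications to boundary value problems. *SIAM J. Numer. Anal.* 11, 1974.

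[Sho70] N. Z. Shor. Utilization of the operation of space dilatation in the minimization of convex functions. *Cybernetics* 6, 1970.

[SS99] M. V. Solodov, B. F. Svaiter. A hybrid approximate extragradient–proximal point algorithm using the enlargement of a maximal monotone operator. *Set-Valued Anal.* 7, 1999.

[Vai96] P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. *Math. Program.* 73, 1996.

[Wol59] P. Wolfe. The secant method for simultaneous nonlinear equations. *Commun. ACM* 2, 1959.
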